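\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\dist{\operatorname{dist}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\Err{\mathcal E}
\newcommand\Qf{\mathcal Q}

\title[Dense complete embedded minimal surfaces]{Every domain of $\R^3$ contains a dense complete embedded minimal surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Complete minimal surfaces, embedded minimal surfaces, dense surfaces, desingularization}
\subjclass[2020]{53A10, 53C42}

\begin{document}

\begin{abstract}
We prove that every domain $D\subset\R^3$ contains a connected complete minimal surface which has no self-intersections and is dense in $D$. Such surfaces approximate any given compact, connected, orientable, embedded minimal surface in $D$, and $D$ contains infinitely many of them which are pairwise disjoint. This settles in dimension three, where self-intersections are stable, the existence problem that Alarc\'on and Castro-Infantes solved in dimensions five and higher by general position.
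\end{abstract}
\maketitle

\section{Introduction and main results}

Complete minimal surfaces with dense image in $\R^3$ have been known for a long time; see the introduction of \cite{AC} for the first examples. Alarc\'on and Castro-Infantes \cite{AC} proved that every domain $D\subset\R^n$, $n\ge3$, contains a complete immersed minimal surface which is dense in $D$. For $n\ge5$ their surfaces can be taken \emph{embedded}, by which we always mean that the immersion is one-to-one. The reason is that in those dimensions a small perturbation removes all double points.

In $\R^3$ no perturbation removes a transverse crossing, and embeddedness is a severe restriction. Colding and Minicozzi \cite{CM} showed that a complete embedded minimal surface of finite topology is proper, hence nowhere dense. Meeks, P\'erez, and Ros \cite{MPR} extended this to finite genus and countably many ends. For infinite genus, a conjecture of Mart\'in, Meeks, Nadirashvili, P\'erez, and Ros (see \cite{FMM}) predicts embedded analogues of Nadirashvili's bounded complete surface \cite{Na}. These would be closed subsets of a domain, so again nowhere dense. In higher dimensions, Aryan and McWeeney \cite{AM} have constructed nonproper complete embedded minimal hypersurfaces lying in a slab.

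We show that density is nevertheless possible, in every domain and with approximation.

\begin{theorem}\label{th:main}
Let $D\subset\R^3$ be a domain, $K$ be a compact connected orientable surface with boundary, and $X\colon K\to D$ be a smooth minimal embedding. For any $\epsilon>0$ there are a connected orientable open surface $M\supset K$ and a minimal immersion $Y\colon M\to D$ such that:
\begin{enumerate}[\rm (I)]
\item $\|Y-X\|_{1,K}<\epsilon$.
\item $Y$ is complete.
\item $Y$ is one-to-one.
\item $\overline{Y(M)}=\overline D$.
\end{enumerate}
\end{theorem}

Nothing is assumed about $D$. It may be all of $\R^3$, or it may be bounded, for instance a thin neighborhood of $X(K)$. In contrast with \cite{AC}, the topology and the conformal type of $M$ are not prescribed; by the results quoted above they cannot be arbitrary.

Two disjoint properly immersed minimal surfaces in $\R^3$ are parallel planes \cite{HM}. Complete embedded surfaces behave in the opposite way.

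\begin{theorem}\label{th:many}
Every domain $D\subset\R^3$ contains an infinite sequence of pairwise disjoint, connected, complete, embedded minimal surfaces, each of which is dense in $D$.
\end{theorem}

Both theorems are proved in Section \ref{sec:main} by the recursive scheme of \cite{AC}. The work lies in moving the boundary of a compact embedded surface far away in the intrinsic metric, keeping the surface embedded, and using only a thin tube around the old boundary. The last requirement leaves the rest of $D$ accessible at later stages. Inside the tube we place a foliation whose leaves are rolled up like a scroll. We then extend the surface by many sheets which cross the leaves at a very small angle, so that any path through the foliation is long.

Two tools are needed. The first (Section \ref{sec:crease}) bends a minimal surface along a curve, passing the resulting force through small catenoidal necks to many new sheets. It takes the place of the Riemann--Hilbert method of \cite{ADFL}, and has the advantage that the resulting immersed surface splits into embedded pieces. The second (Section \ref{sec:scherk}) replaces a curve where two pieces cross by a row of handles modeled on Scherk's singly periodic surface. This idea is due to Traizet \cite{Tr} and Kapouleas \cite{Ka1}, and a general theorem of this kind was announced by Kapouleas in \cite{Ka2}. We prove the version we need, using Whitham's averaging \cite{Wh} and the decomposition into hemispheres of Montiel and Ros \cite{MR}.

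\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|_{r,K}$ for the $C^r$ norm on $K$ and $\dist_X$ for the distance induced by an immersion $X$. A \emph{compact minimal surface} is a minimal immersion $X\colon M\to\R^3$ of a compact surface with smooth boundary $bM$ which extends minimally to a slightly larger surface. We use such extensions freely. Perturbations are small in $C^\infty$ unless otherwise stated.

Let $\nu$ be the unit normal, $H$ the mean curvature, and $J=\Delta+|A|^2$ its linearization. On a nonorientable surface, ``functions'' are sections of the normal bundle. We call $X$ \emph{nondegenerate} if $J$ is invertible under Dirichlet conditions. This can be arranged by shrinking or enlarging $M$ arbitrarily little \cite{Sm}.

\begin{lemma}\label{lem:gp}
Every compact connected minimal surface can be perturbed to one whose self-intersections are transverse and which has finitely many triple points.
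\end{lemma}
\begin{proof}
Enlarge $M$ so that it is nondegenerate. Solutions of $Ju=0$ take arbitrary values on any finite set of interior points. Otherwise a nontrivial combination of Green functions would have zero Cauchy data on $bM$, contradicting unique continuation. By the implicit function theorem, any finite-dimensional space of solutions is tangent to a family of minimal immersions. These immersions are uniformly locally injective, so only a compact set of pairs and triples of distinct points matters. The parametric transversality theorem concludes the proof.
\end{proof}

We use the Mergelyan theorem of \cite[Theorem 5.3]{AFL} in the following form. Let $S$ be a Runge subset of an open Riemann surface, consisting of a smoothly bounded compact domain $K$ and finitely many disjoint arcs attached transversely to $bK$ at one or both endpoints. Let $X\colon K\to\R^3$ be a conformal minimal immersion of class $C^1$, extended over the arcs as regular curves with compatible fields of oriented tangent planes. Then $X$ is a $C^1(S)$ limit of conformal minimal immersions of a neighborhood of $S$.

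\begin{lemma}\label{lem:arcs}
Let $X\colon K\to D$ be a compact, connected, orientable, embedded minimal surface in a domain $D$. Then $D\setminus X(K)$ is connected. Given $x\in D$, there is a surface $\Sigma\to D$ of the same kind, with connected real analytic boundary and with $K\subset\mathring\Sigma$, which is arbitrarily close to $X$ on $K$ and passes arbitrarily close to $x$.
\end{lemma}
\begin{proof}
A path crossing $X(K)$ can be rerouted along one side of the surface, around its boundary, and back along the other side. This gives the first claim. Enlarge $K$ slightly. Attach disjoint arcs in $D\setminus X(K)$ which join the boundary components in a chain, and one more arc ending near $x$. Regard them as cores of bands compatible with the orientation, and apply the Mergelyan theorem. A thin regular neighborhood of $S$ is then embedded and has connected boundary. By harmonicity the approximation is smooth on the original $K$.
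\end{proof}

For $g\in\C^2$ put
\[
 Q(g)=\big(g_1^2-g_2^2,\ i(g_1^2+g_2^2),\ 2g_1g_2\big),
\]
and let $B$ be the symmetric bilinear map with $B(g,g)=Q(g)$. If $g\ne0$, then $\re B(g,\cdot)\colon\C^2\to\R^3$ is onto. Conformal minimal immersions are the maps $\re\int Q(g)$, where $g$ is a \emph{spinor}, that is, a nowhere vanishing pair of holomorphic sections of a square root of the canonical bundle, and $\re Q(g)$ has no periods \cite{KS}.

A minimal annulus, parametrized conformally by a planar domain with coordinate $w$, is \emph{untwisted} if $g=h\sqrt{dw}$ with $h$ single-valued. This means that a loop in $Q(\C^2\setminus\{0\})$, whose fundamental group is $\Z_2$, is trivial. So it depends only on the regular homotopy class of the annulus. If $\Sigma$ is orientable and $b\Sigma$ is connected, then a collar of $b\Sigma$ is untwisted. Indeed, let $\theta$ be a nowhere vanishing holomorphic form on $\Sigma$. The loop $\partial X/\theta$ along $b\Sigma$ is a product of commutators, and $\theta/dw$ has even winding number by the Poincar\'e--Hopf theorem.

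\section{Proof of the main results}\label{sec:main}

Both theorems follow from repeated use of the next lemma.

\begin{lemma}\label{lem:main}
Let $X\colon K\to D$ be a compact, connected, orientable, embedded minimal surface in a domain $D\subset\R^3$. Given $x\in D$, $r\in\mathbb N$, and $\epsilon>0$, there is a surface $Y\colon M\to D$ of the same kind, with $K\subset\mathring M$, such that
\[
 \|Y-X\|_{r,K}<\epsilon,\qquad \dist(x,Y(M))<\epsilon,\qquad \dist_Y(K,bM)>1.
\]
\end{lemma}

\subsection{Proof of Theorem \ref{th:main} assuming Lemma \ref{lem:main}}
By the Mergelyan theorem we may assume that $X$ extends beyond $bK$. Let $\{x_j\}$ be a sequence which visits each point of a countable dense subset of $D$ infinitely often. Starting from $M_0=K$ and $Y_0=X$, the lemma gives embeddings $Y_j\colon M_j\to D$ with $M_{j-1}\subset\mathring M_j$ and
\[
 \|Y_j-Y_{j-1}\|_{j,M_{j-1}}<\epsilon_j,\qquad \dist(x_j,Y_j(M_j))<1/j,\qquad \dist_{Y_j}(M_{j-1},bM_j)>1.
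\]
There is $\eta_j>0$ such that every map within $\eta_j$ of $Y_j$ in $C^1(M_j)$ is an embedding into $D$ and satisfies the last two inequalities. Put $\eta_0=\epsilon$ and choose $\epsilon_j<2^{-j}\min_{i<j}\eta_i$ at each step. Then $Y_j$ converges smoothly on compact subsets of $M=\bigcup M_j$ to a one-to-one minimal immersion $Y\colon M\to D$ satisfying (I) and (IV). A divergent path crosses all but finitely many of the sets $M_j\setminus M_{j-1}$, so $Y$ is complete. \qed

\subsection{Proof of Theorem \ref{th:many} assuming Lemma \ref{lem:main}}
Take a sequence in which every pair $(i,x)$, with $i\in\mathbb N$ and $x$ in a countable dense subset of $D$, occurs infinitely often. At each step we have finitely many disjoint compact surfaces. When $(i,x)$ occurs, let $D'$ be the complement in $D$ of those with index different from $i$. It is a domain by Lemma \ref{lem:arcs}, and it is dense in $D$. Apply Lemma \ref{lem:main} in $D'$ to the $i$-th surface and a point near $x$, starting with a small flat disc if $i$ is new. Choose the errors as above, with $\eta_j$ referring to the embedding of the disjoint union of all current surfaces. The limits have the required properties. \qed

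\subsection{Two tools}
A \emph{crease} consists of a compact connected orientable minimal surface $X_-\colon R_-\to\R^3$ and a minimal annulus $X_+\colon R_+\to\R^3$, glued along one boundary component which both map onto the same real analytic Jordan curve $\Gamma$. Write $X\colon R=R_-\cup R_+\to\R^3$ for the union. Along $\Gamma$, let $e_-$ be the outer conormal of $X_-$ and $e_+$ the inner conormal of $X_+$. We assume that the angle $\beta$ between them never vanishes. Put $n=(e_+-e_-)/|e_+-e_-|$ and call $n^\perp$ the \emph{bisector plane}.

A \emph{supporting family} is a continuous family of untwisted conformal minimal embeddings $Y_s\colon A\to\R^3$, indexed by the points $\Gamma(s)$, of a compact annulus $A\subset\C$ with $0\in\mathring A$, such that:
\begin{itemize}
\item $Y_s(A)$ meets $\Gamma$ only at $Y_s(0)=\Gamma(s)$, and is tangent there to the bisector plane.
\item For some $c>0$ and all $|s'-s|<c$, the signed distance from $\Gamma(s')$ to $Y_s(A)$, positive on the side of $n(s)$, is at least $c|s'-s|^2$.
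\end{itemize}

\begin{proposition}\label{pr:crease}
There is an absolute constant $\beta_0>0$ with the following property. Consider a crease with $\beta\le\beta_0$ and a supporting family. For large $N$ there is a minimal immersion $X_N$ of the connected sum of $R$ with $N$ copies of $A$, formed at points $s_1,\dots,s_N$ of $\Gamma$ and at $0\in A$, and there are two loops around each neck, such that:
\begin{enumerate}[\rm (a)]
\item As $N\to\infty$, the differences between $X_N$ and the maps $X$, $Y_{s_j}$ on the respective summands tend to zero uniformly. They do so smoothly on compact subsets of $R\setminus\Gamma$ and $A\setminus\{0\}$, uniformly in $j$.
\item Cut each neck along either of its loops. Then $X_N$ embeds each of the $N$ pieces cut off. It also embeds the part $V$ of the remaining piece that lies over a fixed neighborhood of $\Gamma$ in $R$.
\item No point of a loop has the same image as another point of $V$ or of one of the $N$ pieces.
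\item Every segment joining the images of the two loops at $s_j$ makes an angle greater than $1/4$ with the bisector plane at $s_j$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{pr:scherk}
Let $X\colon M\to\R^3$ be a compact connected minimal surface. Let $c_1,c_2\subset M$ be disjoint two-sided simple curves, either both closed and interior, or both arcs meeting $bM$ transversely at their endpoints. Assume that $X$ embeds bands around $c_1$ and $c_2$, and that the two images cross transversely, exactly along $\Gamma=X(c_1)=X(c_2)$. Let $M'\subset\mathring M$ be compact.

Then there is a sequence of immersed minimal surfaces, obtained from a neighborhood of $M'$ by replacing the two bands with a single embedded surface, which converge to $X$ smoothly away from $c_1\cup c_2$. The remaining parts lie in neighborhoods of $\Gamma$ shrinking to $\Gamma$.
\end{proposition}

Other self-intersections of $X$ are ignored in this statement, and other sheets may cross $\Gamma$. The two propositions are proved in Sections \ref{sec:crease} and \ref{sec:scherk}.

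\subsection{Proof of Lemma \ref{lem:main} assuming the two propositions}
By Lemma \ref{lem:arcs}, after enlarging $K$, we may assume that $X(K)$ passes near $x$ and that $K$ lies in the interior of an embedded orientable surface $\Sigma\subset D$ with connected analytic boundary. Fix $\alpha>0$ with $4\alpha<\min\{\beta_0,1/5\}$, and a small absolute constant $\delta>0$ determined in Step 2.

\medskip\noindent\emph{Step 1: The foliation.}
Use analytic Fermi coordinates $(s,x_1,x_2)$ around $b\Sigma$, with $s\in\R/2\pi\Z$, in which $\Sigma=\{x_2=0,\ x_1\le0\}$.

Consider the unit speed curve in the $(x_1,x_2)$-plane which passes through $0$ with velocity $(\cos\alpha,-\sin\alpha)$ and turns clockwise. We take its curvature to be an even, bounded, analytic function of arc length $\sigma$, increasing in $|\sigma|$, close to $1$ for $|\sigma|\le\alpha/2$, and very large just beyond. By the Tait--Kneser theorem each half of the curve is simple and stays inside its earlier osculating circles. Thus the two halves spiral inside two small discs and lie in opposite open half-planes $\pm x_2>0$. The curve is therefore bounded, simple, and infinitely long in both directions, and it meets the axis $x_2=0$ only at $0$.

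Shrink the curve by a small factor $r_0$. Keep the letter $\sigma$ for arc length, and let $k(\sigma)\ge1/(2r_0)$ be the new curvature. Let $t$ be the signed distance to the curve in the plane, positive on its convex side. For small $t_*>0$, the functions $(s,\sigma,t)$ are coordinates on a solid torus
\[
 U=\{|\sigma|<200,\ |t|<t_*\}\Subset D\setminus X(K).
\]
We call $t$ the \emph{level} and the surfaces $t=\mathrm{const}$ the \emph{leaves}. The \emph{inclination} of a surface is the angle it makes with the leaves. The set $\Sigma\cap U$ is a graph $t=u(s,\sigma)$ in $\{\sigma\le0,\ t\le0\}$, with inclination in $(0,2\alpha)$. All graphical annuli below are isotopic to it, hence untwisted.

The minimal surface equation for graphs $t=u(s,\sigma)$ has the form
\begin{equation}\label{eq:mse}
 u_{\sigma\sigma}+2a_1u_{s\sigma}+a_2u_{ss}=a_0,
\end{equation}
with coefficients analytic in $(s,\sigma,u,\nabla u)$. Let $\kappa(s,\sigma,t)$ be the value of $a_0$ at $\nabla u=0$. At $t=0$ it is the mean curvature of the leaf times $1+O(r_0)$, so $\kappa=k(\sigma)+O(1)$ with bounded $s$-derivatives. Choosing first $r_0$ and then $t_*$ small, we obtain on $U$
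\begin{equation}\label{eq:kappa}
 \|\kappa(\cdot,\sigma,t)/k(\sigma)-1\|_{C^3}\le\delta^2,\qquad |\nabla t|\le2.
\end{equation}
The geometry is now fixed. Let $\tau>0$ be very small compared with it.

A boundary curve of a minimal surface is \emph{admissible} if it has the form
\begin{equation}\label{eq:adm}
 t=t_0,\qquad \sigma=\sigma_0+\tau f(s)/k(\sigma_0),\qquad \|f\|_{C^3}<\delta,
\end{equation}
and near it the surface is a graph with nonzero inclination. We call $\sigma_0$ its \emph{base}. The second equation in \eqref{eq:adm} divides $U$ in two. The side containing the adjacent graph is \emph{behind} the curve and the other side is \emph{ahead}. The curve $b\Sigma$ is admissible.

\medskip\noindent\emph{Step 2: Two ways of creasing.}
Let $\Gamma$ be an admissible curve at level $t_0$, along which the inclination is less than $2\alpha$. We describe two choices of an annulus $X_+$ and a supporting family $Y_s$. In both, all the annuli are graphs, and $X_+$ lies ahead of $\Gamma$ at levels $\ge t_0$. We also specify a subannulus of each $Y_s$, bounded by an admissible curve on each side of $\Gamma$. This is the part that will be kept after Proposition \ref{pr:crease} is applied. The $Y_s$ solve analytic Cauchy problems for \eqref{eq:mse}, so Bj\"orling's formula parametrizes them conformally on a fixed annulus.

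\smallskip\emph{Flattening.} Let $X_+$ be the solution containing $\Gamma$ and tangent to the leaf along it. Since $\kappa>0$, it rises quadratically. Cut it at a level $t_0+\Delta$.

To define $Y_{s_0}$, take the Cauchy data of $\Gamma$ and its bisector planes, and add $\pm\eta(1-\cos(s-s_0))$ to the value of $u$. Choose the sign so that $\Gamma$ lies on the side of $n$. Keep the part between the levels $t_0\pm\Delta$. If $0<\eta\ll\Delta$ are small, this is a supporting family. The new boundary curves are admissible and as close to $\Gamma$ as we wish. The inclination on all the new annuli is less than $2/3$ of the maximal old inclination along $\Gamma$.

\smallskip\emph{Advancing.} Here we assume that the inclination along $\Gamma$ is less than $\delta\tau/2$. Say that $\sigma$ increases ahead of $\Gamma$; the other case is symmetric. Put
\[
 k_0=k(\sigma_0),\quad \sigma=\sigma_0+\tau y/k_0,\quad t=t_0+\tau^2v/k_0,\quad \hat\kappa(s)=\kappa(s,\sigma_0,t_0)/k_0 .
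\]
The old surface has $|v_y|<\delta$ along $\Gamma=\{y=f(s),\ v=0\}$. Choose any $\ell\in[\frac12+10\delta,\frac12+11\delta]$.

Let $X_+$ solve \eqref{eq:mse} on $f(s)\le y\le1$, with $v=0$ at $y=f$ and $v=\ell$ at $y=1$. In the variables $(s/\tau,y)$ this is an $O(\tau)$ perturbation of a linear, uniformly elliptic equation without zero order term, on a strip of bounded width. The maximum principle, Schauder estimates, and the implicit function theorem give a solution which is $O(\tau)$-close, in $C^2$ of these variables, to
\[
 a_+(s)(y-f)+\tfrac12\hat\kappa\,(y-f)^2,\qquad a_+=\frac{\ell}{1-f}-\frac{\hat\kappa(1-f)}2\in[8\delta,13\delta].
\]
It extends analytically across its boundary \cite{Le}. It increases with $y$ and forms a crease with $n$ pointing towards higher levels.

The bisector plane at $s_0$ has $v_y=a$ and $v_s=-af'(s_0)$ for some $|a|\le14\delta$. Put $f_0=f(s_0)$, and let $Y_{s_0}$ have the following Cauchy data on $y=f_0$:
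\[
 v=\gamma(s):=-af'(s_0)\sin(s-s_0)-C_0\delta^2\big(1-\cos(s-s_0)\big),\qquad v_y=a.
\]
In the unscaled variables these data are uniformly analytic. The Cauchy--Kovalevskaya theorem and Taylor's formula give, in $C^3$ on $|y|\le2$,
\[
 v=\gamma(s)+a(y-f_0)+\tfrac12\big(\hat\kappa(s)+O(\tau)\big)(y-f_0)^2.
\]
Both $|a|\,|f-f_0-f'(s_0)\sin(s-s_0)|$ and $(f-f_0)^2$ are bounded by an absolute constant times $\delta^2(1-\cos(s-s_0))$. Hence, for a large absolute $C_0$,
\[
 v(s,f(s))\le-\delta^2\big(1-\cos(s-s_0)\big),
\]
and we have a supporting family. Keep the part where $v\le\ell$. By \eqref{eq:kappa} its two boundary curves are $y=\mathrm{const}+O(\delta^2)+O(\tau)$ in $C^3$, with an absolute constant in $O(\delta^2)$. So they are admissible if $\delta$ and then $\tau$ are small.

All the new annuli have inclination less than $3\tau$. The level of the boundary rises by at least $\tau^2/(2k_0)$, and its base moves by at most $2\tau/k_0$.

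\medskip\noindent\emph{Step 3: An immersed extension.}
Fix $n_0$ with $(2/3)^{n_0}2\alpha<\delta\tau/2$. Starting from $\Sigma$, we repeatedly crease one boundary curve and apply Proposition \ref{pr:crease}. This replaces the curve by finitely many \emph{successors}. Along each line of succession we flatten $n_0$ times, advance once, and repeat. Curves at level $\ge20\tau$ are left alone.

We let the level change by less than $\tau^3$ in total between consecutive advances. Each cycle then raises the level by at least $\tau^2/(3k_0)$ and moves the base by at most $6/\tau$ times this rise. So all new annuli stay in $\{|\sigma|<150,\ -\tau<t<21\tau\}$, and the lines of succession have bounded length. By K\"onig's lemma the process ends after finitely many operations, in whatever order they are performed. The $i$-th operation will perturb the existing surface by less than $2^{-i}$ times a prescribed amount.

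We now fix the order. Along with the surface $X\colon M\to D$ we keep a finite union $W\subset(-\infty,20\tau)$ of closed intervals of total length less than $\tau^3$. We also keep a decomposition $M=P_0\cup\dots\cup P_m$, with $K\subset P_0$, in which $P_j$ is attached to one earlier piece along a loop $\Lambda_j$. The following conditions will hold.
\begin{enumerate}[\rm (A)]
\item The components of $bM$ are admissible and their levels are not in $W$.
\item At levels outside $W$ the inclination is less than $2\alpha$, and less than $3\tau$ where $t\ge\tau$.
\item Each $P_i$ is embedded. Its part in $U$ lies behind each component of $bM\cap P_i$, strictly so except for that component.
\item No point of $\Lambda_j$ has the same image as another point of $P_0\cup\dots\cup P_j$.
\item If $i<j$ and $\Gamma'$ is a component of $bM\cap P_i$, then $X(\Lambda_j)$ lies strictly below the level of $\Gamma'$ or strictly behind $\Gamma'$.
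\end{enumerate}
They hold initially with $P_0=\Sigma$ and $W=\emptyset$. They survive small perturbations if the boundary is cut again at the same or nearby levels.

Apply Lemma \ref{lem:gp} and pick a lowest boundary curve $\Gamma$, say in $P_i$. Lower it slightly, so that it is strictly the lowest and its level $t_0$ contains no triple point. Crease it as scheduled, with new boundary levels outside $W$. This is possible when advancing because the available interval of levels has length $\delta\tau^2/k_0>\tau^3$. Add to $W$ a very short interval around $t_0$ which misses the levels of all other boundary curves, old and new. Now apply Proposition \ref{pr:crease} with $N$ large.

Through each point of $\Gamma$ passes at most one other sheet of the old surface. By (B) it makes an angle less than $1/5$ with the bisector plane. By (d) it cannot meet both loops of a neck. Cut each neck along a loop that it misses. The $N$ pieces cut off become $P_{m+1},\dots,P_{m+N}$, and the rest of the new surface is added to $P_i$.

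Conditions (A) and (B) follow from (a) and Step 2; the flattenings that precede the first advance take place below level $\tau$. Condition (C) follows from (a) and (b), since $X_+$ lies ahead of $\Gamma$. The new loops satisfy (D) by (c) and by their choice. The addition to $P_i$ is arbitrarily close to the set of points that are ahead of $\Gamma$ and at level $\ge t_0$. By (E) it misses the old loops $\Lambda_j$ with $j>i$, so (D) and (E) persist for the old loops. Finally, the new loops lie near $\Gamma$. They are thus below all boundary curves of $P_0,\dots,P_m$ and behind those of the new pieces, which is (E).

At the end $bM$ lies at levels $\ge20\tau$. The velocity of a Lipschitz path in the set $X(M)$ is almost everywhere tangent to one of its sheets. By (B) and \eqref{eq:kappa}, a path in $X(M)$ from level $\tau$ to level $19\tau$ has length at least $(18\tau-\tau^3)/(6\tau)>2$. By the Arzel\`a--Ascoli theorem, $X(M)$ has a neighborhood $\Omega\subset D$ such that
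\begin{equation}\label{eq:long}
 \text{every path in $\Omega$ from $\Omega\setminus U$ to $U\cap\{t\ge19\tau\}$ has length $>1$.}
\end{equation}

\medskip\noindent\emph{Step 4: Removing the self-intersections.}
All further changes are kept inside $\Omega$. Before each one we cut the surface at a generic level, slightly lower than the previous one but above $19\tau$ and above $W$, and keep the component containing $K$.

Suppose that $P_0\cup\dots\cup P_{j-1}$ has been replaced by an embedded piece $E$, that the later pieces are still embedded, and that (D) still holds for $\Lambda_j,\dots,\Lambda_m$. Apply Lemma \ref{lem:gp}. By (D), the double points between $E$ and $P_j$ avoid all these loops. Since both pieces are embedded, the double points form finitely many disjoint simple curves, which are closed or end at the top level on both sheets. They are two-sided in the orientable piece $P_j$, and hence, by transversality, in $E$.

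Apply Proposition \ref{pr:scherk} to these curves one after another, each time with a sufficiently close approximation. This turns $E\cup P_j$ into an embedded piece. The later pieces and loops are disjoint in the source from the curves treated, so they are only perturbed smoothly. The new handles lie arbitrarily near those curves, whose images miss the images of the later loops by (D). Thus the inductive hypotheses persist.

After the step $j=m$ we have a compact connected embedded surface $Y$, as close to $X$ on $K$ as we wish, whose boundary lies at a level $t_1>19\tau$. By \eqref{eq:long} the distance from $K$ to the boundary exceeds $1$.

It remains to check orientability. The part of $Y$ in the solid torus $\{|\sigma|\le199,\ -t_*/2\le t\le t_1\}$ is properly embedded and misses a circle generating the first homology. So it is two-sided. The rest is a perturbed subdomain of $\Sigma$, attached along a single circle. Hence $Y$ is orientable. \qed

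\section{Bending along a crease}\label{sec:crease}

In this section we prove Proposition \ref{pr:crease}. Arc length on $\Gamma$ extends to a holomorphic coordinate $\zeta$ on both sides. This makes $R$ a bordered Riemann surface with $R_+=\{\im\zeta\ge0\}$ near $\Gamma$. The spinors $g_\pm$ of $X_\pm$ extend across $\Gamma$. Since $\beta$ is small, we may take them in the same bundle and close to each other on $\Gamma$. Near $\Gamma$ we write spinors in the frame $\sqrt{d\zeta}$, whose sign ambiguity is harmless. Put
\[
 m=\tfrac12(g_++g_-),\qquad d=\tfrac12(g_+-g_-),\qquad a=\cos\tfrac\beta4,\qquad b=\sin\tfrac\beta4 .
\]
Let $T$ be the unit tangent of $\Gamma$ and $e$ the unit vector along $e_++e_-$. At any one point of $\Gamma$ a rotation of $\R^3$ gives $g_\pm=(a,\pm ib)$. Therefore, on $\Gamma$,
\begin{equation}\label{eq:md}
 Q(m)=a^2(T-ie),\qquad Q(d)=b^2(T+ie),\qquad B(m,d)=-iab\,n .
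\end{equation}

\subsection{The model}
Freeze $m$ and $d$ at a point of $\Gamma$. The spinor $m+id\cot z$ has no zeros and tends to $g_\pm$ as $\im z\to\pm\infty$. Identify the bisector plane with $\C$. By \eqref{eq:md}, the corresponding surface is
\[
 X^*(z)=\Big(a^2z+b^2\,\overline{(z+\cot z)},\ \ 2ab\log|\sin z|\Big)\in\C\times\R n .
\]
For small $b$, the map $X^*$ is injective on $\{|\sin z|\ge b/3\}$ and on each component of $\{0<|\sin z|\le3b\}$. It suffices to check this on each level set of $|\sin z|$. On $\{|\sin z|\ge10b\}$ the antiholomorphic term has derivative at most $b^2+1/100$, and any two points are joined by a path of length at most twice their distance. So the first component of $X^*$ is injective there. Each lower level set consists of ovals around the poles, whose images wind once monotonically around the axis of the neck. At levels between $b/3$ and $10b$ these images have diameter $O(b)$, so they are disjoint.

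The two loops are the ovals $|\sin z|=b$ and $|\sin z|=b\exp(-1)$. By the above they carry no double point of $X^*$. As $b\to0$, the maps $X^*(bz)/b$ converge to the catenoid $(z+1/\bar z,\,2\log|z|)$. There the segments joining the loops have slope at least $1/(1+\cosh1)>1/3$.

\subsection{The spinor}
Let $p=\operatorname{length}(\Gamma)/N$ and $\zeta_j=s_j=jp$. Let $g^0$ equal $m+id\cot(\pi\zeta/p)$ on a fixed neighborhood of $\Gamma$, joined to $g_\pm$ by a fixed cutoff. Away from its poles, $\bar\partial g^0$ is exponentially small in $N$.

Let $h_s\sqrt{dw}$ be the spinor of $Y_s$, and write $h_j=h_{s_j}$. By \eqref{eq:md} and the tangency assumption, after reflecting $A$ if necessary, we have $\lambda_jh_j(0)=id(\zeta_j)/\pi$ for numbers $\lambda_j$ bounded away from $0$ and $\infty$. Put
\[
 w_j=-\frac{p^2\lambda_j^2}{\zeta-\zeta_j},\qquad\text{so that}\quad \sqrt{dw_j}=\frac{p\lambda_j}{\zeta-\zeta_j}\sqrt{d\zeta}.
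\]
Remove from $R$ the sets $\{w_j\notin A\}$, each consisting of two discs of size $O(p^2)$. The result is the required connected sum.

By Runge approximation and compactness, there is a finite-dimensional space $\mathcal V$ of holomorphic maps $A\to\C^2$ such that, for every $s$, the map
\begin{equation}\label{eq:V}
 v\mapsto\Big(v(0),\ \re\oint B(h_s,v)\,dw\Big)\in\C^2\times\R^3
\end{equation}
is onto. Here the integral is over a core circle of $A$ avoiding $0$. Let $\mathcal F$ be a finite-dimensional space of pairs of holomorphic sections on $R$, chosen below independently of $N$. For $v_j\in\mathcal V$ and $f\in\mathcal F$ put $q_j=\lambda_jv_j(0)$ and
\[
 \tilde g=g^0+f+\sum_j\chi(|\zeta-\zeta_j|)\,\frac{p\lambda_j\big(h_j(w_j)+v_j(w_j)-h_j(0)\big)}{\zeta-\zeta_j},\qquad g=\tilde g-G\bar\partial\tilde g .
\]
Here $\chi$ is a fixed monotone cutoff and $G$ is a fixed integral operator solving the $\bar\partial$-equation on a neighborhood of $R$. The form $\bar\partial\tilde g$ extends smoothly over the removed discs. We use the norm $\|(v,f)\|^2=\sum|v_j|^2+N|f|^2$ and work in its unit ball.

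For $|\zeta-\zeta_j|\ge p/4$ the $j$-th fraction is $pq_j/(\zeta-\zeta_j)+O(p^3|\zeta-\zeta_j|^{-2})$. Thus on $|\zeta-\zeta_j|<p/2$ we have
\begin{equation}\label{eq:local}
 g=\frac{p\lambda_j(h_j+v_j)(w_j)}{\zeta-\zeta_j}+r_j(\zeta),
\end{equation}
where $r_j$ is holomorphic and bounded on the whole disc, and
\[
 r_j(\zeta_j)=m(\zeta_j)+f(\zeta_j)+(\mathcal Hq)_j+p\sum_l\mathcal K(\zeta_j,\zeta_l)q_l+O(p).
\]
In this formula $\mathcal K$ is a fixed smooth kernel coming from $G$, and
\[
 (\mathcal Hq)_j=\sum_{l\ne j}\frac{\chi(|\zeta_j-\zeta_l|)}{j-l}\,q_l
\]
is a truncated discrete Hilbert transform. Its norm on $\ell^2$ is bounded by an absolute constant.

\subsection{The periods}
The real periods of $Q(g)$ vanish if they vanish on the circles $|\zeta-\zeta_j|=p/4$, on the core circles of the copies of $A$, and on a homology basis of $R$ contained in $\mathring R_-$. By \eqref{eq:local} and the residue theorem, the first two conditions read
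\begin{align}
 \im B\big(id(\zeta_j)/\pi+q_j,\ r_j(\zeta_j)\big)+O(p)&=0,\label{eq:P1}\\
 \re\oint Q(h_j+v_j)\,dw+O(p)&=0.\label{eq:P2}
\end{align}
Measure these in $\ell^2$, and give the finitely many periods on $R_-$ the weight $\sqrt N$. We obtain a quadratic polynomial map $\mathcal P$ of $(v,f)$. Its second derivative is bounded independently of $N$, and the terms $O(p)$ contribute $O(p)$ to its first derivative. This holds because the linear part of $(v,f)\mapsto(r_j)_j$ is bounded into $\ell^2$ of the supremum norms. By \eqref{eq:md} every component of $\mathcal P(0)$ is $O(p)$, so $\|\mathcal P(0)\|=O(\sqrt p)$.

We claim that $d\mathcal P(0)$ has a right inverse bounded independently of $N$. By \eqref{eq:V}, the linearization of \eqref{eq:P2} can be solved with $q_j$ prescribed, so we disregard it. Since $|d|\le\beta_0$ and $|m|$ is close to $1$, the operator
\[
 q\mapsto\Big(\im B(q_j,m(\zeta_j))+\im B\big(id(\zeta_j)/\pi,(\mathcal Hq)_j\big)\Big)_j
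\]
has a bounded right inverse when the absolute constant $\beta_0$ is small. Apply it to a target of norm $1$. What is left to solve is $N^{-1/2}$ times a pair $((\omega(\zeta_j))_j,P)$, where $\omega\colon\Gamma\to\R^3$ is bounded in $C^1$ and $P$ is a bounded vector of periods on $R_-$. Such pairs $(\omega,P)$ form a precompact set in the supremum norm. It therefore suffices to attain finitely many of them, up to a small error in that norm, with $q_j$ and $f$ bounded.

Given $(\omega,P)$, use Runge approximation to choose a holomorphic pair $\dot g_-$ on $R$ such that $2\re B(g_-,\dot g_-)$ has periods $P$. Next choose $\dot g_+$, holomorphic near the annulus $R_+$, such that
\begin{equation}\label{eq:jump}
 \tfrac1{2\pi}\re\big(B(g_+,\dot g_+)-B(g_-,\dot g_-)\big)
\end{equation}
is uniformly close to $\omega$ on $\Gamma$. Form $\dot g^0$ from $\dot g_\pm$ as $g^0$ was formed from $g_\pm$, and put $q_j=i(\dot g_+-\dot g_-)(\zeta_j)/(2\pi)$. Then $\dot g^0$ has the same poles as
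\[
 p\sum_j\Big(\frac{\chi(|\zeta-\zeta_j|)}{\zeta-\zeta_j}+\mathcal K(\cdot,\zeta_j)\Big)q_j .
\]
Up to an exponentially small error, the difference is holomorphic on $R$. It converges as $N\to\infty$ to some $f$: near $bR$ the sums are Riemann sums, and the maximum principle does the rest. Include $f$ in $\mathcal F$. On $(q,f)$ the linearized periods agree up to $o(1)$ with those of $\dot g^0$, which tend to \eqref{eq:jump} and $P$. A Neumann series now proves the claim.

The contraction principle gives a zero of $\mathcal P$ with $\|(v,f)\|=O(\sqrt p)$. By the Cauchy--Schwarz inequality, $g-g^0=O(\sqrt p)$ at distance at least $p/4$ from the $\zeta_j$. Also $v_j=O(\sqrt p)$, and $r_j$ differs from the regular part of $g^0$ by $O(\sqrt p)$. With \eqref{eq:local} this shows that $g$ has no zeros. Let $X_N=\re\int Q(g)$, normalized to agree with $X$ at a point of $\mathring R_-$.

\subsection{The shape of the surface}
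After rescaling by $\pi/p$ at points of $\Gamma$, the maps $X_N$ subconverge smoothly to the models $X^*$ away from the poles. We take the loops given by the model at $\zeta_j$. Then (d) holds.

Let $x,y\in R$ be near $\Gamma$ and outside the inner loops. Integrate along a path which leaves $\Gamma$ vertically, with detours of size $O(p)$ around the poles, and runs parallel to $\Gamma$ at distance at least $p\log(1/p)$. This gives
\begin{equation}\label{eq:mother}
 X_N(x)-X_N(y)=X(x)-X(y)+O\big(p+\sqrt p\,|x-y|\big).
\end{equation}
On the $j$-th copy of $A$ the spinor is $(h_j+v_j-p\lambda_jr_j/w)\sqrt{dw}$, and $r_j=m(\zeta_j)+O(\sqrt p+p/|w|)$. Let $x_j$ be a point on a loop of that neck. Integration and \eqref{eq:md} give
\begin{equation}\label{eq:daughter}
 X_N(w)-X_N(x_j)=Y_{s_j}(w)-\Gamma(s_j)-\frac{2ab}\pi\,p\log\frac{|w|}p\ n(s_j)+O\big(p+\sqrt p\,|w|\big).
\end{equation}
These formulas and the estimates on $g$ prove (a).

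The map $X$ is bi-Lipschitz near $\Gamma$. By \eqref{eq:mother}, two points of $V$ with the same image are at distance $O(p)$. At that scale $X_N$ converges to an injective part of a model or to a linear embedding, so the points coincide. On the $j$-th piece, $dX_N-dY_{s_j}=O(\sqrt p+p/|w|)$. Hence $X_N$ is injective where $|w|\ge Cp$, for a large constant $C$. By \eqref{eq:daughter}, any other double point of the piece has both preimages in $|w|=O(p)$, where the model excludes it. This proves (b).

For (c), it remains to suppose that a point $w$ of the $j$-th piece has the same image as a point of a loop at $s_l$, with $l\ne j$. Put $\varrho=|s_l-s_j|\ge p$. By \eqref{eq:mother} and \eqref{eq:daughter},
\[
 \Gamma(s_l)-Y_{s_j}(w)=-\frac{2ab}\pi\,p\log\frac{|w|}p\ n(s_j)+O\big(p+\sqrt p\,(|w|+\varrho)\big).
\]
Since $Y_{s_j}$ meets $\Gamma$ only at $w=0$, both $\varrho$ and $|w|$ tend to zero as $N\to\infty$, and they are comparable. Taking the signed distance to $Y_{s_j}(A)$ gives
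\[
 c\varrho^2\le-c'p\log(\varrho/p)+Cp+C\sqrt p\,\varrho
\]
with $c'>0$. As $c\varrho^2-C\sqrt p\,\varrho\ge-C'p$, the ratio $\varrho/p$ is bounded. In the limit we get a double point of $X^*$ on one of its loops, which is impossible. \qed

\section{Desingularizing a double curve}\label{sec:scherk}

In this section we prove Proposition \ref{pr:scherk}. We may assume that $M$ is nondegenerate. In the case of arcs, fix a compact domain $M''\subset\mathring M$ containing $M'$ in its interior; all assertions then refer to the part of the surface over $M''$. We put $p=1/N$, and write $O(p^\infty)$ for quantities which are $O(p^m)$ for every $m$.

\subsection{Scherk's surfaces}
Given two planes crossing along the vertical axis and a period length, there is an embedded singly periodic Scherk surface with that vertical period. Its four wings converge exponentially to half-planes parallel to the given ones, and it depends smoothly on the data. Let $\rho$ denote the coordinate along the wings, pointing away from the axis. Horizontal mirror planes, half a period apart, cut the surface into \emph{cells}. Up to four points on the equator, the Gauss map identifies each cell with a hemisphere and the quotient surface with the sphere. It turns $J$ into a multiple of $\Delta_{S^2}+2$.

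Call a function \emph{rapidly decreasing} if it decays faster than all powers of $\rho$, together with all its derivatives. The Fredholm alternative on $S^2$, and Fourier series on the wings, give the first of two facts.

\smallskip\noindent\textbf{(S1)} \emph{If $h$ is periodic and rapidly decreasing, and $\int h\nu=0$ over a period, then $Jv=h$ has a periodic solution which on each wing is a constant plus a rapidly decreasing function.} It can be chosen to depend smoothly on parameters.

\smallskip
On a cell truncated at $\rho=\rho_1$ put
\[
 \Qf^*(w)=\int|\nabla w|^2-|A|^2w^2,\qquad \|w\|_*^2=\int|\nabla w|^2+(1+\rho)^{-4}w^2 .
\]

\noindent\textbf{(S2)} \emph{If $\int|A|^2w\nu=0$, then $\Qf^*(w)+C\Qf^*(w,\nu_3)^2\ge c\|w\|_*^2$.} The constants are uniform for large $\rho_1$ and for compact families of Scherk surfaces.

\smallskip
To prove (S2), consider first the whole hemisphere. By the Neumann spectrum, $\Qf^*$ has index one and its kernel is spanned by $\nu_1,\nu_2$. The function $\nu_3$ is not in the kernel, and $\Qf^*(\nu_3)=0$. A Lorentzian form is nonnegative on the orthogonal complement of a null vector, and vanishes there only on multiples of that vector. So $\Qf^*(w,\nu_3)=0$ implies $\Qf^*(w)\ge0$, with equality only for linear functions of $\nu$.

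If (S2) failed, a normalized sequence of counterexamples with $\rho_1\to\infty$ would converge weakly to some $w$. By Hardy's inequality the zero order integrals converge. Then $\Qf^*(w,\nu_3)=0$ and $\Qf^*(w)\le0$, so $w$ is linear, and $w=0$ by orthogonality. The Dirichlet integrals then tend to zero too, a contradiction.

\subsection{Approximate solutions}
Choose coordinates $(s,\xi)$, $\xi\in\R^2$, around $\Gamma$ in which the two bands are $\xi_1=0$ and $\xi_2=0$. We take $s$ to be arc length on $\Gamma$ and the $\xi$-directions normal to $\Gamma$. Let $M^c$ be $M$ cut along $c_1\cup c_2$, and let $r=|\xi|$ on its four half-bands. Graphs over $M^c$ are taken along a transverse field which is a coordinate field on the bands.

An \emph{ansatz} consists of the following objects, all smooth in $p\ge0$.
\begin{itemize}
\item A phase $\phi(s;p)$ with $\phi'=\partial_s\phi>0$, which increases by $2\pi$ around $\Gamma$ in the closed case.
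\item A function $f(\cdot\,;p)$ on $M^c$, smooth up to the cuts, which vanishes on $bM$ and for $p=0$.
\item A smooth family of embedded surfaces $S(s;p)\subset\R^2\times\R/2\pi\Z$, with coordinates $(\eta,z)$. Outside a compact set, $S(s;p)$ consists of four graphs over the coordinate half-planes, of the form $p^{-1}f(s,p\rho;p)+w(s,\rho,z;p)$ with $w$ rapidly decreasing.
\end{itemize}
For $\vartheta\in\R/2\pi\Z$ it defines a surface $M_{p,\vartheta}$, given near $\Gamma$ by
\[
 \big(\xi/p,\ \phi(s;p)/p+\vartheta\big)\in S(s;p)
\]
and elsewhere by the graph of $f$. We cut off $w$ at a fixed distance from $\Gamma$, at a cost $O(p^\infty)$. For small $p$ this surface is embedded over the two bands. Let $p\psi$ be its normal velocity as $\vartheta$ varies.

By Taylor's formula the mean curvature of $M_{p,\vartheta}$ is $H^o+p^{-1}h$. Here $H^o$ is the mean curvature of the graph of $f$, cut off where $\rho$ is bounded, and $h$ is a rapidly decreasing function on $S(s;p)$, smooth in $(s,p)$.

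\begin{lemma}\label{lem:ansatz}
There is an ansatz with $H=O(p^\infty)$ in every $C^k$ norm, including derivatives in $\vartheta$. In it, $S(s;0)$ is a Scherk surface for the flat metric $|d\eta|_s^2+dz^2/\phi'(s;0)^2$, with mirror planes $z\in\pi\Z$. Here $|d\eta|_s^2$ is the metric of the normal plane at $\Gamma(s)$.
\end{lemma}

\begin{proof}
We first derive a conservation law. The average over $\vartheta$ of the area near $\Gamma$ is $p$ times an integral over $s$ and $S(s;p)$, whose integrand involves $\phi$ only through $\phi'(s)$. Vary $\phi$ in the direction of a compactly supported function $\chi(s)$, keeping $S$ and $f$ fixed. The average varies by $p\int F\chi'\,ds$, where $F(s;p)$ is the integral over $S(s;p)$ of the $\phi'$-derivative of the integrand. That derivative is rapidly decreasing, so $F$ is smooth. On the other hand, the normal velocity is $\chi\psi$, and $\psi=-\nu_3/\phi'+O(p)$.

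Suppose that $H^o=O(p^m)$ and $h=p^mh_m+O(p^{m+1})$. The first variation formula then gives
\begin{equation}\label{eq:cons}
 p\,\partial_sF=c(s)\,p^m\int_{S(s;0)}h_m\nu_3+O(p^{m+1}),\qquad c(s)\ne0 .
\end{equation}
If $S(s;0)$ is a Scherk surface, differentiating the area element gives
\begin{equation}\label{eq:F}
 F(s;0)=\frac1{2\pi}\int_{S(s;0)}\nu_3^2=\frac{E(s)}{\phi'(s;0)^2},
\end{equation}
where $E(s)>0$ depends only on the angle between the bands.

We prove by induction that one can achieve
\begin{equation}\label{eq:Am}
 H^o=O(p^m),\qquad h=O(p^m),\qquad \partial_sF=O(p^m).
\end{equation}
For $m=1$, take $\phi'$ proportional to $\sqrt E$ and take the corresponding Scherk surfaces. Let $f/p$ equal the asymptotic offsets of their wings near the cuts.

Assume \eqref{eq:Am}. By \eqref{eq:cons}, the vector $\int h_m\nu$ is normal to $\Gamma$. Replace $f$ by $f+p^mu$, where $u$ vanishes on $bM$, is continuous across $c_1,c_2$, and cancels the $p^m$ term of $H^o$. By nondegeneracy, such a $u$ exists with any prescribed jumps of its normal derivative across $c_1$ and $c_2$. It is smooth up to the cuts. In the case of arcs we first cut off the data outside a neighborhood of $M''$, which shrinks with $m$. The values of $u$ on $c_1,c_2$ displace the double curve by a vector $p^mV(s)$. Translate $S(s;p)$ by $p^{m-1}V(s)$, and deform its wings by $O(p^m)$ to fit the new $f$.

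To find the effect on $h_m$, blow up by $1/p$ at $\Gamma(s)$. Up to a rigid translation and terms $O(p^{m+1})$, we have moved the surface by $p^m$ times the sum of a linear vector field and a periodic field which is affine in $\rho$ on the wings. So $h_m$ changes by the derivative of the mean curvature along a deformation through singly periodic surfaces with asymptotically flat wings. To first order, these wings are parallel to the tangent planes of the half-bands deformed by $u$, at the displaced double point.

For such a periodic surface, the divergence theorem says that $\int H\nu$ over a period is the period length times the sum of the four conormals. Opposite conormals cancel unless the derivative of $u$ jumps. Hence $\int h_m\nu$ changes by a nonzero multiple of each jump times the normal of the corresponding band. The two normals span the normal plane of $\Gamma$, so we can choose the jumps to make $\int h_m\nu=0$.

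By (S1), a further deformation of $S$ of order $p^m$ removes $h_m$. Its constants on the wings change $f$ only by $O(p^{m+1})$. Now $H^o$ and $h$ are $O(p^{m+1})$, and $F$ has changed by $O(p^m)$.

Finally replace $\phi$ by $\phi+p^m\phi_m$, and add to $S$ the deformation of order $p^m$ which dilates the Scherk surface to the new period. This keeps $h=O(p^{m+1})$ and changes $f$ by $O(p^{m+1})$. By \eqref{eq:F} it adds $-2E\phi_m'/\phi'^3$ to the $p^m$ coefficient of $F$. Choose $\phi_m'$ to make this coefficient constant. In the closed case, choose the constant so that $\oint\phi_m'=0$. This completes the induction, and Borel's lemma gives the ansatz.
\end{proof}

Differentiating in $\vartheta$ shows that $J\psi=O(p^\infty)$ on $M_{p,\vartheta}$. We need one more consequence. Let $\omega$ be a smooth function supported away from $c_1\cup c_2\cup bM$. By nondegeneracy there are immersions $X^\varepsilon$ with the boundary values of $X$ and mean curvature $\varepsilon\omega$. They are minimal near the double curve. The proof above applies to them, smoothly in $\varepsilon$, and gives $H=\varepsilon\omega+O(p^\infty)$. Differentiating at $\varepsilon=0$, we obtain functions $u_\omega$ on $M_{p,\vartheta}$ with
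\begin{equation}\label{eq:test}
 Ju_\omega=\omega+O(p^\infty),\qquad |u_\omega|\le p^{-C},
\end{equation}
which vanish on the boundary in the closed case.

\subsection{The linear estimate}
Let $\|\cdot\|$ be the $L^2$ norm on $M_{p,\vartheta}$.

\begin{lemma}\label{lem:linear}
There is $C$ such that $\|u\|\le p^{-C}\|Ju\|$ for all small $p$ and all $\vartheta$. In the closed case this holds when $u$ vanishes on the boundary and $\int u\psi=0$. In the case of arcs it holds when $u$ has compact support over the interior of $M''$.
\end{lemma}

\begin{proof}
Write $\Err$ for any quantity bounded by $p^{-C}\|Ju\|(\|u\|+\|Ju\|)+O(p^\infty)\|u\|^2$. It suffices to show that $\|u\|^2\le\Err$. Let $\Qf$ denote the form $\int|\nabla u|^2-|A|^2u^2$ on $M_{p,\vartheta}$; it is scale invariant.

Put $\rho_1=p^{-1/4}$. The \emph{outer region} $O$ is the complement of $\{\rho<\rho_1\}$; it converges smoothly to $M^c$. Cut $\{\rho\le\rho_1\}$ along the sets $\phi/p+\vartheta\in\pi\Z$ into consecutive cells $Z_j$, and rescale by $1/p$. Each $Z_j$, together with its neighbors, is parametrized by truncated cells of one Scherk surface, with the cuts on its mirror planes. Let $\nu$ now denote the normal of that Scherk surface. The metrics differ by $O(p(1+\rho))$. The potentials $|A|^2$ differ by $O(p(1+\rho)^{-4})$, since $p^2\rho_1^4=p$. The function $\psi$ differs from a fixed nonzero multiple of $\nu_3$ by $p$ times a rapidly decreasing function.

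On $Z_j$ write
\[
 u=a_j\psi+u_j,\qquad u_j=\nu\cdot V_j+w_j,
\]
with $a_j\in\R$, $V_j$ horizontal, and $w_j$ satisfying the orthogonality condition in (S2). Put $b_j^2=|V_j|^2+\|w_j\|_*^2$. We regard $u_j=u-a_j\psi$ as a function on the whole surface. Then $\|Ju_j\|^2\le\Err$.

\smallskip\emph{Lower bound on a cell.} The function $\nu\cdot V_j$ is a Jacobi field of the model with zero Neumann data on the cuts. So it lies in the kernel of $\Qf^*$ up to $O(p^\infty)$. Since $\nu_3$ vanishes on the cuts, integration by parts gives $\Qf_{Z_j}(u_j,\nu_3)^2\le\Err$. Hence $\Qf^*(w_j,\nu_3)^2\le Cp^2b_j^2+\Err$. By (S2) and the exponential decay of $\nabla\nu$,
\begin{equation}\label{eq:cell}
 \Qf_{Z_j}(u_j)\ge c\|w_j\|_*^2-Cp|V_j|^2-\Err .
\end{equation}

\emph{The differences $d_j=a_{j+1}-a_j$.} Let $I_j$ be the cut between $Z_j$ and $Z_{j+1}$, and let $\partial$ be the conormal derivative on it pointing into $Z_{j+1}$. Test $Ju_j$ against a fixed bump function $\chi$ centered on $I_j$ with $\int_{I_j}\chi\,\partial\nu_3\ne0$. On $Z_{j+1}$ we have $u_j=u_{j+1}+d_j\psi$, and $\Qf_{Z_{j+1}}(\psi,\chi)$ is bounded away from zero. Therefore
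\begin{equation}\label{eq:dj}
 d_j^2\le C(b_j^2+b_{j+1}^2)+\Err .
\end{equation}

\emph{Summation.} Integrate by parts in $\sum_j\Qf_{Z_j}(u_j)+\Qf_O(u)$. The interior terms are $\Err$. The terms on $\rho=\rho_1$ cancel up to $\Err$, because $\psi=O(p^\infty)$ there. The cut $I_j$ contributes
\[
 d_jW_j+2d_j\int_{I_j}\psi\,\partial u_j-d_j^2\int_{I_j}\psi\,\partial\psi,\qquad W_j=\int_{I_j}(u\,\partial\psi-\psi\,\partial u).
\]
On $I_j$ the function $\psi$ is $p$ times a rapidly decreasing function. By interior elliptic estimates and \eqref{eq:dj}, the last two terms are at most $Cp(b_j^2+b_{j+1}^2)+\Err$.

By Green's formula, the $W_j$ differ from one another by at most $p^{-C}\|Ju\|+O(p^\infty)\|u\|$. Moreover $\sum d_j=0$: in the closed case the indices are cyclic, and in the case of arcs $a_j=0$ at both ends. Thus $\sum d_jW_j=\Err$. Together with \eqref{eq:cell} this gives, with integrals over $O$ in the unscaled metric,
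\begin{equation}\label{eq:garding}
 \sum_j\|w_j\|_*^2+\int_O|\nabla u|^2\le Cp\sum_j|V_j|^2+C\int_Ou^2+\Err .
\end{equation}

\emph{Conclusion.} The limit normals of the wings span the horizontal plane, and the mean of $w_j$ across a wing at $\rho=\rho_1$ is $O(\sqrt{\rho_1}\,\|w_j\|_*)$. So
\begin{equation}\label{eq:trace}
 p\sum_j|V_j|^2\le C\int_{bO}u^2+Cp\rho_1\sum_j\|w_j\|_*^2+\Err .
\end{equation}
The inclusion and the trace map of $H^1(M^c)$ into $L^2$ are compact. Hence for every $\eta>0$ there are finitely many functions $\omega_l$, supported in the interior of $M^c$, such that for small $p$
\[
 \int_Ou^2+\int_{bO}u^2\le\eta\int_O|\nabla u|^2+C_\eta\sum_l\Big(\int u\,\omega_l\Big)^2 .
\]
The last sum is $\Err$ by \eqref{eq:test} and Green's formula. For small $\eta$, \eqref{eq:garding} and \eqref{eq:trace} now show that $\int_Ou^2$ and all the $b_j^2$ are $\Err$. By \eqref{eq:dj}, so are the $d_j^2$. Therefore $\|u-a_0\psi\|^2\le\Err$. In the closed case $u\perp\psi$, and in the case of arcs we may take $a_0=0$. Either way $\|u\|^2\le\Err$.
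\end{proof}

\subsection{Exact solutions}
The surfaces $M_{p,\vartheta}$ have bounded geometry at scale $p$. So the constants in the Schauder estimates, and in the quadratic estimate for the mean curvature $H(u)$ of a normal graph, are bounded by powers of $1/p$.

In the case of arcs, Lemma \ref{lem:linear} and duality give a right inverse $\mathcal G$ of $J$ on $L^2$ over $M''$, of norm at most $p^{-C}$. Let $\chi$ be a cutoff supported over the interior of $M''$ and equal to $1$ near $M'$. By interior estimates and the contraction principle, the equation
\[
 u=\mathcal G\big(\chi\,(Ju-H(u))\big)
\]
has a solution which is $O(p^\infty)$ in $C^{2,1/2}$ on the support of $\chi$. Its graph is minimal where $\chi=1$.

In the closed case, consider the operator $(u,\mu)\mapsto Ju-\mu\psi$, where $u$ vanishes on the boundary, $u\perp\psi$, and $\mu\in\R$. It has index zero. Pairing with $\psi$ bounds $\mu$, because $J\psi=O(p^\infty)$ and $\|\psi\|^2\ge cp$. By Lemma \ref{lem:linear} the operator has an inverse of norm at most $p^{-C}$. So for each $\vartheta$ there is a unique small solution of $H(u)=\mu\psi$. It is smooth and periodic in $\vartheta$, and it is $O(p^\infty)$ together with its $\vartheta$-derivative. At a critical point of the area of its graph as a function of $\vartheta$, the first variation formula gives
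\[
 0=\mu\big(\|\psi\|^2+O(p^\infty)\big).
\]
Hence $\mu=0$, and the graph is minimal.

In both cases the correction is $O(p^\infty)$, so the surface is still embedded over the two bands. The convergence follows from the form of the ansatz. This proves Proposition \ref{pr:scherk}, and with it Lemma \ref{lem:main} and Theorems \ref{th:main} and \ref{th:many}. \qed

\end{document}
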